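# Resummation with a controlled remainder in non-equilibrium scalar field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** The pinch singularities of non-equilibrium $g^2\phi^4$ theory are resummed, with a proof that everything left out is small. The field is massive and has an ultraviolet cutoff, and momentum transfers below a scale that vanishes with $g$ are removed from the vertex. The initial state is Gaussian, with an arbitrary smooth positive distribution. I bound the diagrams of every topology and show that the truncated series approximates the exact quantum evolution. For times up to a fixed multiple of $g^{-4}$, the exact propagator converges to a resummed one whose distribution solves the nonlinear Boltzmann–Nordheim equation.

## 1 Introduction

Altherr and Seibert [1] found that the pinch singularities of real-time perturbation theory fail to cancel out of equilibrium. Altherr [2] regulated them with a width and summed the chain of self-energy insertions on one line. His calculation takes the self-energy as given, omits the other topologies, and is formal. The singularities were later understood as secular terms [3]. The resummation was extended to time-dependent distributions in a fixed background [4], and kinetic equations were obtained from the Kadanoff–Baym equations [5]. These works do not bound the difference from the exact dynamics.

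For classical waves such bounds exist, both at equilibrium [6] and away from it [7]. For quantum systems, the derivations of nonlinear kinetics hold term by term [8], or assume properties of the evolved state [9], or concern other scalings and shorter times [10]. The strongest result at kinetic times that I know is due to Madsen, Nam, Spohn and Tran [11]. They prove exponential damping of the propagator of lattice fermions in dimension $d\geq4$, for short kinetic times, in a *Gibbs state*. The nonlinear problem out of equilibrium is left open there and in [12]. This paper solves it for the following scalar model.

Put $\lambda=g^2$. The field lives on a three-dimensional torus of side $L$. Its modes are $k\in(2\pi/L)\mathbb Z^3$ with $|k|\le\Lambda$, and $\omega=\sqrt{k^2+m^2}$ with $m>0$. Write $p=(\sigma,k)$ and $\bar p=(-\sigma,-k)$, and set

$$a_{(+,k)}=a_k,\qquad a_{(-,k)}=a^\dagger_{-k},\qquad \phi_k=(2\omega)^{-1/2}\textstyle\sum_\sigma a_{(\sigma,k)} .$$

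The Hamiltonian is

$$H=\sum_k\omega\, a_k^\dagger a_k+\lambda\,\Theta V\Theta,\qquad V=\frac1{4!L^3}\sum_{k_1+\dots+k_4=0}\ \prod_{i=1}^4\chi(k_i)\phi_{k_i}\prod_{i=2}^4h\Big(\frac{k_1+k_i}{\delta}\Big).\tag{1}$$

The functions $\chi$ and $h$ are smooth, real and even, and $\chi$ is supported in $|k|\le\Lambda$. The function $h(q)$ is $0$ for $|q|\le1$ and $1$ for $|q|\ge2$. It removes forward scattering, so $V$ is normal-ordered and tadpoles vanish.

The operator $\Theta$ projects on particle numbers $\mathcal N\le L^4$, far above the typical value $O(L^3)$. It makes $H$ self-adjoint and keeps moments finite. It is not included in the Feynman rules, and its effect is estimated in section 3.

The initial state is the centred Gaussian state with

$$\langle a_pa_{p'}\rangle=\delta_{p'\bar p}\,(n_p+\theta(\sigma)),\qquad n_p=n(\sigma k).$$

The distribution $n$ is smooth and strictly positive, and otherwise arbitrary. I take the limit

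$$\lambda\to0,\qquad \lambda^{\epsilon}\le\delta\to0,\qquad \lambda^{-3}\le L\le\exp(\lambda^{-\epsilon/2}),\qquad \epsilon=10^{-4},\tag{2}$$

and follow the system up to the time $T=\kappa/\lambda^2$. Constants $C$ depend only on $m,\Lambda,\chi,h,n$. The number $\kappa$ is small but fixed, and $\lambda$ is taken small afterwards.

No width is introduced. Each Keldysh line is a sum of a bounded number of terms

$$e^{-i\sigma\omega(t-s)}\,b(k)\,\vartheta(t,s),\qquad \vartheta\in\{1,\ \theta(t-s),\ \theta(s-t)\},\tag{3}$$

and the pinches appear as powers of $\lambda^2t$.

Which diagrams matter when $\lambda^2t$ is of order one, and does their sum describe the exact system? Section 2 answers the first question and section 3 the second. Section 4 carries out the sum and states the main theorem.

## 2 $g^2\phi^4$ theory

I consider all connected two-point diagrams with $j\le\lambda^{-\epsilon}$ vertices. Section 3 needs slightly more general rules than the Keldysh ones:

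- Each line has the form (3), with $b$ taken from a fixed finite set of smooth functions of compact support. The factors $\chi/\sqrt{2\omega}$ are included in $b$.
- Each vertex time is either integrated over a subinterval of $[0,T]$ or frozen at a value in $[0,T]$.

Amplitudes include the factor $\lambda^j$. A sum over diagrams means $1/j!$ times the sum over labelled diagrams with ordered legs. The signs $\sigma$ and the choices in (3) contribute at most $C^j$ terms.

In position space, $b$ acts by convolution with a finite measure. The product of the $h$'s at a vertex is a superposition of plane waves $\prod_i e^{ik_i\cdot x_i}$, with total weight bounded uniformly in $\delta$. Each plane wave only translates the legs.

The plan is to remove insertions and ladders without losing logarithms, and then to gain a power of $T$ from what is left. This organization is that of Deng and Hani [7]. The estimates needed here are proved below.

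### Self-energy insertions

Stationary phase and Poisson summation give the standard Klein–Gordon estimate

$$\sup_x\Big|L^{-3}\sum_kb(k)e^{ik\cdot x-i\omega u}\Big|\le C(1+|u|)^{-3/2},\qquad |u|\le L.\tag{4}$$

Only boundedly many periodic images matter, since the infinite-volume kernel decays rapidly for $|x|>2|u|+1$.

Define recursively a *melonic line* as a chain of bare lines separated by zero or more sunsets. A *sunset* is a pair of vertices joined by three melonic lines. For a line $G$ and a sunset $\Sigma$, put

$$\|G\|_0=\sup_{t,s,k}|G(t,s;k)|,\qquad \|G\|_1=\frac1T\iint dt\,ds\,\|G(t,s)\|_{L^\infty_x},\qquad \|\Sigma\|=\iint dt\,dt'\,\|\Sigma(t,t')\|_{L^1_x}.$$

Since momenta are bounded, the $L^2_x$ and $L^\infty_x$ norms of $G(t,s)$ are at most $C\|G\|_0$. Up to translations, a sunset is $\lambda^2G_1G_2G_3$ in position space. Hölder's inequality gives

$$\|\Sigma\|\le C\kappa\,\|G_1\|_1\|G_2\|_0\|G_3\|_0.\tag{5}$$

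If one of its vertices is frozen, at most one time integral remains, and (5) holds with $\|G_1\|_0$ in place of $\|G_1\|_1$.

Now take a chain with $r$ sunsets and fix their times. The phases of its bare lines combine into $e^{-i\omega u}$, where $u$ is $\pm t$ plus terms independent of $t$, and $|u|\le(r+1)T\le L$. The right side of (4) is integrable in $u$, so

$$\|G\|_0+\|G\|_1\le C^{r+1}\prod_i\|\Sigma_i\|.\tag{6}$$

By induction, a melonic line with $j$ vertices has both norms bounded by $C(C\kappa)^{j/2}$.

### Ladders

In a general diagram, repeatedly replace a triple line and its two outer lines by one melonic line. If no vertex remains, the diagram is *melonic*. If a line joins a vertex to itself, the amplitude vanishes because of $h$.

In the remaining case, call a double line $uv$ a *middle rung* if there are two further double lines $u'v'$ and $u''v''$, with $u$ joined to $u',u''$ and $v$ joined to $v',v''$. The six vertices must be distinct. Delete such a rung, and join $u'$ to $u''$ and $v'$ to $v''$ by *rails*. Repeat until no middle rung is left.

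Both ends of a rail lie on other double lines. Hence no tadpole or triple line is created, and a rail is never one of the two lines of a deleted rung. The deleted rungs form ladders, each running along a pair of rails. What remains is the *core*, with $\nu\ge1$ vertices.

At fixed times and transferred momentum $q$, a deleted rung contributes $\lambda^2\Pi(q)$. Here $\Pi$ is the Fourier transform of the product $G_1G_2$ of its two lines, and it is supported in $|q|\le2\Lambda$. The Cauchy–Schwarz inequality gives

$$\lambda^2\iint dt\,dt'\,L^{-3}\sum_q|\Pi(q)|\le C\lambda^2\iint dt\,dt'\,\|G_1G_2\|_{L^2_x}\le C\kappa\,\|G_1\|_1\|G_2\|_0,\tag{7}$$

with the same modification as before for frozen vertices.

At fixed $q$, the rung only shifts the momenta along its two rails by $\pm q$. I therefore fix the times, transfers and plane waves of the deleted rungs, and the times of the sunsets on the lines of the core. The core will be bounded uniformly in these data. Integrating over them afterwards with (5)–(7) costs $C^j\kappa^{(j-\nu)/2}$.

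### The core

The time $t_v$ of a core vertex now enters in three ways:

- through a phase $e^{-i\Omega_vt_v}$, where $\Omega_v=\sum_i\sigma_i\omega(k_i)$ runs over its four legs;
- through the indicator function of an interval;
- through step functions on bare lines to other unfrozen core vertices.

There are at most $2\nu$ such step functions. Replace each by the trapezoid that equals $1$ on $[\eta,T]$ and vanishes outside $[0,2T]$, with $\eta=T^{-\nu}$. This alters the integrand on a set of times of volume at most $2\nu\eta T^{\nu-1}$. It therefore changes the core by at most $(C\lambda)^\nu/T$.

The Fourier transform of the trapezoid has $L^1$ norm at most $C\nu\ln T$. After expanding each trapezoid in Fourier modes, the time integrals factorize. The one at $v$ is bounded by $F(\Omega_v-\alpha_v)$, where $F(E)=\min(T,2/|E|)$ and $\alpha_v$ is independent of the momenta. A frozen vertex gives $1$, which is smaller than either bound used below.

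For $|q|\ge\delta$, and with both momenta in the ball, one has

$$L^{-3}\sum_kF\big(\sigma\omega(k)+\sigma'\omega(q-k)-\alpha\big)\le C\delta^{-1}\ln T.\tag{8}$$

Indeed, the set where the argument of $F$ has modulus below $E$ has volume at most $CE/\delta$. For $\sigma=-\sigma'$ this holds because uniform convexity of $\omega$ on bounded sets makes the derivative along $q$ at least $|q|/C$ in modulus. For $\sigma=\sigma'$, use polar coordinates about the unique, nondegenerate extremum $k=q/2$. Passing to the lattice replaces $E$ by $E+C/L$. Since $L\ge T$, a dyadic sum over $E$ gives (8).

To apply (8), join the two external legs to an auxiliary vertex of degree two. All degrees are even, so the graph has no bridge. Dismantle it by repeating the following step.

1. If there is a vertex of degree two, delete it (type I).
2. Otherwise delete a vertex of degree three (type II). If possible, choose one joined by a double line to a vertex of degree four.
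3. Delete all bridges and isolated vertices.

A vertex of degree less than four always exists, because the graph was connected and not 4-regular. In the absence of bridges, deleting it does not disconnect its component. A step thus lowers the loop number by one (type I) or two (type II). The first step removes the auxiliary vertex. If there are $A$ steps of type I and $B$ of type II, then $A-1+2B=\nu$.

Sum over the momenta in the reverse order of deletion. At each chosen vertex, two momenta can be varied with their sum fixed, and this sum has modulus at least $\delta$ because of $h$. Such a vertex costs the right side of (8), and a second free momentum costs $C$. The momentum of a bridge is fixed by conservation. The remaining $(\nu-A+1)/2$ vertices cost $T$ each. Hence

$$|\text{core}|\le\kappa^{\nu/2}\,T^{-(A-1)/2}\,\big(C\nu^2\delta^{-1}\ln^3T\big)^\nu+(C\lambda)^\nu/T.\tag{9}$$

**Lemma.** $A-1\ge\nu/334$.

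*Proof.* Consider one step, with chosen vertex $v$. After $v$ is removed, the bridges arrange the rest of its component into a tree of pieces. Each side of each bridge is adjacent to $v$, since there was no bridge before. So every piece meets at most three deleted lines, and at most one piece meets three. A piece is either a single vertex or survives as a component. Let $c$ be the number that survive.

A step of type II cannot have $c=0$. The component would have two loops and minimal degree three, so it would be a triple line. Components therefore disappear only in steps of type I. It follows that $\sum(c-1)_+\le A$. Also $A\ge2$, since the last step is of type I and is not the first.

Call a step *quiet* if it is of type II, has $c=1$, and is followed by a step of type II. Call it *loud* otherwise. There are at most $3A$ loud steps, of which at most $2A$ are of type II.

Say that a step *hits* a vertex if that vertex has degree at least three and loses a line. A step makes at most $2+3c$ hits. The loud steps together make at most $6A+12A=18A$.

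There is no vertex of degree two before or after a quiet step. Only two cases are then possible.

- (a) The vertex $v$ has single lines to three vertices of degree four, and nothing else is deleted.
- (b) The vertex $v$ has a double line to a vertex $w$ of degree three. Both disappear, and two distinct vertices of degree four lose one line each, one to $v$ and one to $w$.

Let $B_a$ and $B_b$ count these steps. In neither case does $v$ have a double line to a vertex of degree four. So whenever a double line joins vertices of degrees three and four, the next step is loud.

The number of vertices of degree three starts and ends at zero. Case (a) raises it by two, and case (b) leaves it unchanged. Hence $2B_a\le18A$.

For each double line $vw$ removed in case (b), consider the first step $S$ that hit $v$ or $w$. There are four possibilities.

- $S$ is loud. This accounts for at most $18A$ double lines.
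- $S$ is quiet and hits only one of $v,w$. The next step is then loud. This accounts for at most $3\cdot3A$ double lines.
- $S$ is of kind (a) and hits both. This accounts for at most $B_a\le9A$ double lines.
- $S$ is of kind (b) and hits both. Then $vw$ is the next rung of a ladder after the double line removed in $S$.

In the last case the double line removed in $S$ determines $vw$. It cannot itself belong to the last case, since it would then be a middle rung. Therefore $B_b\le2(18+9+9)A=72A$.

Altogether $B\le83A$, and $\nu\le167A\le334(A-1)$. ∎

### The sum over diagrams

There are at most $(C\nu)^\nu$ cores with $\nu$ vertices. The rails of the ladders can be chosen in at most $(C\nu)^{2\nu}$ ways. The lengths of the ladders, the tree-like melonic insertions and the orderings of legs give at most $C^j$ choices.

By the lemma, the power of $T$ in (9) is at most $\lambda^{20\epsilon\nu}$ for small $\lambda$. Since $\nu$ and $\delta^{-1}$ are at most $\lambda^{-\epsilon}$, the other factors in (9) and the counting factors $\nu^{3\nu}$ cost at most $\lambda^{-7\epsilon\nu}$. The second term of (9) is smaller still. Summing over $\nu$ proves the following.

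**Proposition 1.** *For $1\le j\le\lambda^{-\epsilon}$, the absolute values of the melonic diagrams of order $j$ sum to at most $(C\kappa)^{j/2}$. Those of all other diagrams sum to at most $\lambda^\epsilon(C\kappa)^{j/2}$. The bounds are uniform in the external momentum and times.*

## 3 The remainder

Proposition 1 does not yet say anything about the exact dynamics. At equilibrium, the remainder is controlled through the invariance of the Gibbs state [6, 11], which is not available here. Instead I construct a density matrix that solves the equation of motion up to a very small error, and then use unitarity.

The construction combines the Glauber–Sudarshan representation [13] with a perturbative version of the heat-flow transport map of Kim and Milman [14]. Related perturbative maps appear in lattice field theory [15]. I work in the interaction picture.

### A transport map

The vectors $z$ with $z_{\bar p}=\bar z_p$ form a real Euclidean space, with $z\cdot z'=\sum_pz_pz'_{\bar p}$. Let $\gamma$ be its standard Gaussian density, and let $\zeta$ and $y$ be independent random vectors with this density. Let $\varrho(z)$ be the projector on the coherent state with amplitudes $\sqrt{n_p}\,z_p$. The initial state is $\mathbb E\,\varrho(\zeta)$.

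Multiplying $\varrho$ by $a_p$, on either side, amounts to applying a first-order differential operator. Hence

$$-i[V(t),\varrho]=\mathcal L_t\varrho,$$

where $\mathcal L_t$ has order at most four. It is a sum of at most $L^C$ monomials in $z$ and $\partial$, with bounded degrees and bounded coefficients.

For the moment, treat $\lambda$ as a formal variable. The Keldysh series for normal-ordered expectation values defines a real formal density $P_t$, equal at each order to a polynomial times $\gamma$:

$$\int e^{\xi\cdot z}P_t(z)\,dz=e^{\xi^2/2+W_t(\xi)}.$$

Here $W_t$ is the sum of connected diagrams with at least one vertex and with external legs $\xi/\sqrt n$.

Inserting a field $a_{p'}$ at a time $s\le t$ defines a second formal density $Q_t$. Its generating function has the additional factor $W'_t(\xi)$, the sum of connected diagrams containing that field. By the Heisenberg equation, both densities obey

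$$\frac d{dt}\int fP_t=\lambda\int(\mathcal L_tf)P_t\tag{10}$$

for every polynomial $f$.

Define $P^r$, for $0\le r\le1$, by replacing $W_t(\xi)$ with $W_t(r\xi)$. Thus $P^0=\gamma$ and $P^1=P_t$. The Hermite identity $(-\partial)^\alpha\gamma=\gamma\,\mathbb E_y(z+iy)^\alpha$ gives

$$U^r:=\ln\frac{P^r}{\gamma}=\ln\mathbb E_y\,e^{W_t(r(z+iy))},\qquad \frac{Q_t}{P_t}=\frac{\mathbb E_y\big[(W'_te^{W_t})(z+iy)\big]}{\mathbb E_y\,e^{W_t(z+iy)}}.\tag{11}$$

Both are sums of connected diagrams, in which each leg of a $W$ or $W'$ is either left open or contracted through $y$.

Differentiating the generating function gives $r\partial_rP^r=-\partial\cdot(zP^r+\partial P^r)$. This is the continuity equation

$$\partial_rP^r=-\partial\cdot(X^rP^r),\qquad X^r=r^{-1}\partial U^r.$$

Every $W$ has a leg, so no negative power of $r$ occurs in $X^r$. Solve by iteration

$$\Phi^r=\zeta+\int_0^rdr'\,X^{r'}(\Phi^{r'}),$$

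and put

$$\Phi=\Phi^1,\qquad M=(D\Phi)^{-1}=\sum_{l\ge0}(1-D\Phi)^l,\qquad Y=(Q_t/P_t)(\Phi).$$

The functionals $f\mapsto\mathbb Ef(\Phi^r)$ and $f\mapsto\int fP^r$ obey the same equation in $r$ and agree at $r=0$. Since $X=O(\lambda)$, they agree at every order. Therefore

$$\mathbb Ef(\Phi)=\int fP_t,\qquad \mathbb E[Yf(\Phi)]=\int fQ_t.\tag{12}$$

### Bounds on the map

A term of order $j\geq1$ in $\Phi$ is a connected diagram with a root leg and with open legs carrying $\zeta$. Its internal lines are of three kinds: Keldysh lines inside a $W$, contractions through $y$, and directed lines recording the substitution of one $X$ into another.

These marks determine the term, and its $r$-integral has modulus at most one. So each labelled diagram occurs with total weight at most $C^j/j!$. The new lines have the form (3) with $\vartheta=1$. Their multipliers contain a bounded number of factors $n$ and $n^{-1/2}$, which is where positivity of $n$ is used.

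The same description applies to $Y$, and to $M$ with one more kind of directed line. A derivative in $t$ freezes one of the $j$ vertices at time $t$.

By Wick's theorem, the mean square of any component is obtained by pairing the open legs of two copies. For $\Phi$ and $Y$ the result is connected, since each copy has an odd number of open legs. For $M$, sum over the second index, which joins the copies. One obtains two-point diagrams of order $2j$, with weights at most $C^j/(2j)!$.

Proposition 1 now bounds the order-$j$ part of each component of $\Phi$, $\partial_t\Phi$, $M$, $Y$ and $\partial_tY$ by $(C\kappa)^{j/2}$ in $L^2(\gamma)$, for $2j\le\lambda^{-\epsilon}$.

These parts are polynomials of degree $d\le2j+1$. For such polynomials a $\zeta$-derivative costs at most $\sqrt d$ in $L^2$, and hypercontractivity [16] states that $\|\cdot\|_q\le(q-1)^{d/2}\|\cdot\|_2$ for $q\geq 2$. Thus, for fixed $q$ and any fixed number of derivatives,

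$$\|\text{order-}j\text{ part}\|_{L^q(\gamma)}\le C_q^{\,j+1}\kappa^{j/2}.\tag{13}$$

### Comparison with the exact evolution

Let a hat denote truncation at order $N=\lceil K\ln L\rceil$, where $K$ is a large constant. By (2), $2N\le\lambda^{-\epsilon}$. Consider the residual

$$\mathcal R(f)=\frac d{dt}\mathbb E[\hat Yf(\hat\Phi)]-\lambda\,\mathbb E[\hat Y(\mathcal L_tf)(\hat\Phi)].$$

The argument applies equally with $\hat Y$ replaced by $1$.

For any polynomial $J(\zeta)$, the chain rule and Gaussian integration by parts give, in real coordinates,

$$\mathbb E[J\,\partial_if(\hat\Phi)]=\sum_l\mathbb E\big[f(\hat\Phi)\,(\zeta_l-\partial_l)(\hat M_{li}J)\big]+\sum_l\mathbb E\big[J\,(1-D\hat\Phi\,\hat M)_{li}\,\partial_lf(\hat\Phi)\big].$$

Applying this at most four times to each term yields

$$\mathcal R(f)=\sum_{|\alpha|\le4}\mathbb E\big[S_\alpha\,\partial^\alpha f(\hat\Phi)\big].\tag{14}$$

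The $S_\alpha$ do not depend on $f$. For $\alpha\ne0$, every term of $S_\alpha$ contains a factor $1-D\hat\Phi\,\hat M$.

Do the same with the untruncated formal series. Then $S_\alpha=0$ for $\alpha\neq0$, and $\mathcal R(f)=0$ for all polynomials, by (10) and (12). The lowest nonzero order of $S_0$ would be orthogonal to every polynomial, so $S_0=0$ too. It follows that the truncated $S_\alpha$ contain only orders above $N$.

Each $S_\alpha$ is a sum of at most $L^C$ products, with a bounded number of factors in each. Hölder's inequality and (13) give, for small $\kappa$,

$$\|S_\alpha\|_2\le L^C(C\kappa)^{N/2}\le L^{C-K}.\tag{15}$$

Now take $f=\varrho$ in (14), and use the weighted trace norms $\|Z\|_{(w)}=\|(\mathcal N+1)^wZ\|_{\rm tr}$ with $w=1,2$. A derivative of $\varrho$ is the Weyl translate of a finite-rank operator involving boundedly many quanta. Hence

$$\|\partial^\alpha\varrho(z)\|_{(2)}\le C(1+|z|^2)^2,$$

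and so $\|\mathcal R(\varrho)\|_{(2)}\le L^{C-K}$.

It remains to account for $\Theta$. The operator $V-\Theta V\Theta$ vanishes on states with $\mathcal N\le L^4-4$. Therefore, for every $l$,

$$\big\|[V(t)-\Theta V(t)\Theta,\varrho(z)]\big\|_{(2)}\le C_l\,L^{C-4l}(1+|z|^2)^{l+4}.$$

By (13), the expectation of this at $z=\hat\Phi$, weighted with $|\hat Y|$, is at most $C_lL^{C+12-l}$, provided $\kappa$ is small in terms of $l$. Fix $l$ and $K$ large, and then fix $\kappa$.

The operators

$$\hat\rho_t=\mathbb E\,\varrho(\hat\Phi),\qquad \hat\rho'_t=\mathbb E[\hat Y\varrho(\hat\Phi)]$$

then solve the exact von Neumann equation up to errors of at most $L^{-20}$ in $\|\cdot\|_{(2)}$. The first is exact at $t=0$. For the second,

$$\|\hat\rho'_s-a_{p'}\hat\rho_s\|_{(2)}\le L^{-20}.$$

Indeed, $a_{p'}\varrho=\mathcal D\varrho$ for a first-order operator $\mathcal D$, and $\int fQ_s=\int(\mathcal Df)P_s$. So the argument leading to (15) applies to this difference as well.

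The exact evolution $\mathcal U$ is unitary, commutes with $\Theta$, and is the identity where $\mathcal N>L^4$. It therefore enlarges $\|\cdot\|_{(w)}$ by at most $(L^4+1)^w$. Duhamel's formula gives in turn, for the exact state $\rho(t)$,

$$\|\rho(s)-\hat\rho_s\|_{(2)}\le CL^{-11},\qquad \|\mathcal U(t,s)\,a_{p'}\rho(s)\,\mathcal U(t,s)^\dagger-\hat\rho'_t\|_{(1)}\le CL^{-7}.$$

Finally, ${\rm Tr}(a_p\hat\rho'_t)=\sqrt{n_p}\,\mathbb E[\hat Y\hat\Phi_p]$. By (12), its terms of order at most $N$ are those of the Keldysh series. By (13), the others sum to at most $L^{C-K}$. This proves the following.

**Proposition 2.** *For $0\le s\le t\le T$, the exact correlation $\langle a_p(t)a_{p'}(s)\rangle$ differs from its Keldysh series, truncated at order $N$, by at most $L^{-1}$. The exact density matrix is within $L^{-1}$ of $\hat\rho_t$ in trace norm.*

## 4 The resummed propagator

By Propositions 1 and 2, the exact propagator equals the melonic sum up to $O(\lambda^\epsilon)$. This sum is dominated by a geometric series, so its limit can be taken term by term. Write $\tau=\lambda^2t$ and $\tau'=\lambda^2s$.

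Call a line or a sunset *tight* if the part of $\|G\|_1$ or $\|\Sigma\|$ coming from time differences above $R$ vanishes as $\lambda\to0$ and then $R\to\infty$. Three statements hold for each melonic diagram, by induction on its order.

1. With its external phases removed, a line converges uniformly to a function of $(\tau,\tau',k)$. This function is continuous, apart from the step factor of a bare line.
2. If the sign $\sigma$ changes along the chain, the limit is zero. Otherwise the line is tight.
3. Every sunset is tight.

Consider first a sunset whose lines satisfy 1 and 2. If one of them changes sign, put it in the place of $G_2$ in (5). Then $\|\Sigma\|\to0$.

Otherwise the sunset inherits tightness from $G_1$. For bounded $u=t-t'\neq0$, the momentum sums in $\lambda^{-2}\Sigma$ are Riemann sums, and the region where $h\ne1$ has volume $O(\delta^3)$. They converge uniformly to a function continuous in $(\tau,k)$. By (5), its supremum over $k$ is integrable in $(\tau,u)$.

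Consider next a chain of such sunsets. By tightness, restrict each of them to $|t_i-t'_i|\le R$. Identifying $t_i$ with $t'_i$ in the step functions then costs $O(\lambda^2)$ at fixed $R$. What remains is an integral over the slow times $\tau_i$.

A change of sign at a sunset leaves a factor $e^{\pm2i\omega\tau_i/\lambda^2}$. Since $\omega\ge m$, the integral tends to zero uniformly, by the Riemann–Lebesgue lemma. Without a change of sign the integral has a continuous limit. In that case the argument in (4) is $\pm\big(t-s-\sum_i(t_i-t'_i)\big)$, which gives tightness. This completes the induction.

To identify the limit, let $G^>_{\sigma\sigma'}(t,s;k)$ be the melonic part of $\langle a_{(\sigma,k)}(t)\,a_{(\sigma',k)}(s)^\dagger\rangle$, with the free phases removed. Let $G^<$ have the opposite operator order. Order by order, they obey the Kadanoff–Baym equation

$$\begin{aligned}\partial_tG^\gtrless_{++}(t,s)=&-\sum_\sigma\int_0^tdt'\,e^{i\omega(t-\sigma t')}(\Sigma^>-\Sigma^<)(t,t')\,G^\gtrless_{\sigma+}(t',s)\\&+\sum_\sigma\int_0^sdt'\,e^{i\omega(t-\sigma t')}\,\Sigma^\gtrless(t,t')\,(G^>-G^<)_{\sigma+}(t',s).\end{aligned}\tag{16}$$

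Here $\Sigma^\gtrless$ is the sunset built from three lines $G^\gtrless$, with the factor $\lambda^2/3!$ and the form factors of both vertices.

Let $f(\tau,k)$ be the limit of $G^<_{++}(t,t;k)$, summed over all orders. The commutation relations hold order by order, so the limit of $G^>_{++}(t,t;k)$ is $1+f$. The limit of $\lambda^{-2}e^{i\omega u}\Sigma^\gtrless(t,t-u)$ is then

$$S^\gtrless(\tau,u;k)=\frac1{3!}\int\frac{d^3k_1d^3k_2}{(2\pi)^6}\,v^2\sum_{\sigma_1,\sigma_2,\sigma_3}e^{iu(\omega-\sum_i\sigma_i\omega_i)}\prod_{i=1}^3\big(f(\tau,\sigma_ik_i)+\theta(\pm\sigma_i)\big).\tag{17}$$

In this formula $k_1+k_2+k_3=k$, and $v^2$ is the product of $\chi^2/2\omega$ over all four legs. Define

$$Z(\tau,k)=\int_0^\infty du\,(S^>-S^<)(\tau,u;k).\tag{18}$$

By the bounds above, this converges absolutely for almost every $\tau$, and it is integrable in $\tau$.

Integrate (16) in $t$, starting from $s$. The terms with $\sigma=-$ vanish in the limit. So does the second line, by tightness, since there $t'\le s\le t$. The limiting functions therefore obey

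$$\partial_\tau G^\gtrless_{++}=-Z\,G^\gtrless_{++}\qquad(\tau>\tau').\tag{19}$$

At equal times the second line does contribute. Using $\frac d{dt}G^<_{++}(t,t)=2\,{\rm Re}\,\partial_tG^<_{++}(t,s)|_{s=t}$ and integrating in the same way, one finds

$$\partial_\tau f=\int_{-\infty}^\infty du\,\big[(1+f)S^<-fS^>\big].$$

Because $m>0$, only the three sign patterns of type $(+,+,-)$ conserve energy. The two-body phase space is bounded and continuous in the energy, so Fourier inversion gives

$$\begin{aligned}\partial_\tau f=\frac12\int\frac{d^3k_1d^3k_2}{(2\pi)^6}\,&v^2\,2\pi\delta(\omega+\omega_3-\omega_1-\omega_2)\\&\times\big[(1+f)(1+f_3)f_1f_2-ff_3(1+f_1)(1+f_2)\big],\end{aligned}\tag{20}$$

where now $k+k_3=k_1+k_2$ and $f_i=f(\tau,k_i)$. The right side is locally Lipschitz in the supremum norm, so the continuous solution with $f(0)=n$ is unique.

Solving (19), and obtaining the components with $\sigma=-$ by conjugation, gives the main result.

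**Theorem.** *There is a $\kappa>0$, depending only on $m,\Lambda,\chi,h,n$, with the following property. Equation (20) has a unique continuous solution on $[0,\kappa]$ with $f(0)=n$. In the limit (2), uniformly in $k$ and in $0\le s\le t\le\kappa/g^4$, the exact dynamics of (1) satisfies*

$$\langle a_k^\dagger(t)a_k(t)\rangle=f(\tau,k)+o(1),$$

$$\langle\phi_k(t)\phi_{-k}(s)\rangle=\frac{(1+f(\tau',k))\,\mathcal E(k)+f(\tau',-k)\,\overline{\mathcal E(-k)}}{2\omega}+o(1),\tag{21}$$

*where $\tau=g^4t$, $\tau'=g^4s$ and*

$$\mathcal E(k)=\exp\Big(-i\omega(t-s)-\int_{\tau'}^{\tau}d\tau''\,Z(\tau'',k)\Big).$$

The four Keldysh components follow from (21) by conjugation and time ordering. The width $\Gamma=2\,{\rm Re}\,Z$ and the energy shift ${\rm Im}\,Z$ are computed from the evolving distribution. Neither $h$ nor $\Theta$ appears in (17)–(21).

The relation to the earlier resummations can be read off from (20). Write its right side as $\mathcal C[f]$. Then

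$$f=n+\tau\,\mathcal C[n]+\tfrac12\tau^2\,\mathcal C'[n]\,\mathcal C[n]+\dots$$

The linear term is the single pinch of [1, 2]. A chain of fixed self-energies, as in [2, 4], replaces the linearized collision operator $\mathcal C'[n]$ by multiplication by $-\Gamma$. It misses the rest of the $\tau^2$ term, which comes from pinches inside the self-energy and is of the same order.

## 5 Conclusion and outlook

Equations (20) and (21) have the form that kinetic theory predicts. What is new is that they are proved for an exact quantum evolution, arbitrarily far from equilibrium, over times in which the distribution changes by a finite amount. No closure, gradient expansion or assumption on the evolved state is made. The step that makes this possible is the construction of section 3, which turns bounds on diagrams into a trace-norm bound on the state.

The result has definite limits. It requires a mass, an ultraviolet cutoff, a homogeneous state with $n>0$, and a small value of $\kappa$. It also requires the removal of momentum transfers below $\delta$, so it does not cover the unmodified local vertex. Restoring those transfers would require resumming the time-dependent thermal mass and exploiting cancellations between soft exchanges, which I have not done. The massless theory of [2] and the case of fermions remain open as well.

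## References

[1] T. Altherr and D. Seibert, hep-ph/9405396.

[2] T. Altherr, *Resummation of perturbation series in non-equilibrium scalar field theory*, CERN-TH.7336/94.

[3] P. F. Bedaque, hep-ph/9410415; C. Greiner and S. Leupold, hep-ph/9804239; P. Millington and A. Pilaftsis, arXiv:1304.7249.

[4] B. Garbrecht and M. Garny, arXiv:1108.3688.

[5] L. P. Kadanoff and G. Baym, *Quantum Statistical Mechanics* (Benjamin, 1962); M. Drewes, S. Mendizabal and C. Weniger, arXiv:1202.1301.

[6] J. Lukkarinen and H. Spohn, Invent. Math. 183 (2011) 79.

[7] Y. Deng and Z. Hani, Invent. Math. 233 (2023) 543.

[8] N. M. Hugenholtz, J. Stat. Phys. 32 (1983) 231; D. Benedetto, F. Castella, R. Esposito and M. Pulvirenti, Commun. Math. Phys. 277 (2008) 1.

[9] L. Erdős, M. Salmhofer and H.-T. Yau, J. Stat. Phys. 116 (2004) 367; X. Chen and J. Holmer, arXiv:2312.08239.

[10] T. Chen and M. Hott, arXiv:2106.03825; E. Cárdenas and T. Chen, arXiv:2306.03300.

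[11] P. S. Madsen, P. T. Nam, H. Spohn and M.-B. Tran, arXiv:2605.13499.

[12] J. Lukkarinen and S. Pirnes, arXiv:2610.31374.

[13] R. J. Glauber, Phys. Rev. 131 (1963) 2766; E. C. G. Sudarshan, Phys. Rev. Lett. 10 (1963) 277.

[14] Y.-H. Kim and E. Milman, Math. Ann. 354 (2012) 827.

[15] M. Lüscher, Commun. Math. Phys. 293 (2010) 899.

[16] E. Nelson, J. Funct. Anal. 12 (1973) 211.
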